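\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}

\title[Conductivities with less than one derivative]{Reconstruction of conductivities with less than one derivative}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
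We give a direct algorithm which computes an isotropic conductivity in dimension $n\ge3$ from its Dirichlet to Neumann map, when the conductivity has less than one derivative. For every $p>2$ it applies to bounded, uniformly positive conductivities in $W^{s,p}$ with $s>s_0(p)$, where $s_0(p)<1$ is explicit and independent of $n$. Such conductivities may be discontinuous and of infinite Dirichlet energy. In the latter case the averaged scattering data diverge at high frequency. We identify the divergent part, compute it from the same data and subtract it. The algorithm makes no assumption on exceptional points, and it converges at a logarithmic rate for noisy data.
\end{abstract}
\maketitle

\section{Introduction}
Let $\Omega\subset\R^n$ be a bounded Lipschitz domain. By a conductivity we mean a measurable function $\gamma$ on $\Omega$ which lies between two positive constants. A voltage $f\in H^{1/2}(\partial\Omega)$ produces the potential $u\in H^1(\Omega)$ with
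\begin{equation}\label{cond}
\nabla\cdot\gamma\nabla u=0\ \text{ in }\Omega,\qquad u=f\ \text{ on }\partial\Omega,
\end{equation}
and the Dirichlet to Neumann map $\Lambda_\gamma:H^{1/2}(\partial\Omega)\to H^{-1/2}(\partial\Omega)$ is given by
\[
\langle\Lambda_\gamma f,v|_{\partial\Omega}\rangle=\int_\Omega\gamma\nabla u\cdot\nabla v\,dx,\qquad v\in H^1(\Omega).
\]
Calder\'on \cite{Cal} asked whether $\Lambda_\gamma$ determines $\gamma$, and how $\gamma$ can be calculated. This paper concerns the second question. It is the one that matters in Electrical Impedance Tomography, where there is no reason to expect a differentiable conductivity.

In the plane, Nachman \cite{N96} reconstructed conductivities with two derivatives. Brown and Uhlmann \cite{BU} proved uniqueness with one derivative, and Knudsen and Tamasan \cite{KT} made that proof constructive in $C^{1+\epsilon}$. Astala and P\"aiv\"arinta \cite{AP} then removed all regularity assumptions.

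For $n\ge3$, uniqueness for smooth conductivities is due to Sylvester and Uhlmann \cite{SU}, and reconstruction to Nachman \cite{N88} and Novikov \cite{Nov}. Haberman and Tataru \cite{HT} and Caro and Rogers \cite{CR} extended uniqueness to Lipschitz conductivities, and Haberman \cite{H} to $W^{1,n}$ for $n=3,4$. Reconstruction was extended to $C^1$ by Garc\'\i a and Zhang \cite{GZ} and to Lipschitz conductivities by Caro, Garc\'\i a-Ferrero and Rogers \cite{CGR}. Regularized algorithms for noisy data and smoother conductivities are found in \cite{KLMS} and \cite{KR}.

Much more has recently been learned about uniqueness. It fails for bounded measurable conductivities in three dimensions \cite{OAI}. Chen, Jiang, Liu and Tao proved that it holds in $W^{1,n}$ \cite{C1}, in $W^{1,2}$ and in $W^{s,p}$ with $s-n/p>\sqrt3-1$ \cite{C2}, and that it fails in $W^{1,q}$ for $q<2$ \cite{C3}. See also \cite{Hol} for H\"older conductivities in three dimensions. Below one derivative, the proof in \cite{C2} takes two conductivities with the same data and shows that their ratio gains regularity. It does not produce $\gamma$ from $\Lambda_\gamma$.

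There is an obstacle to doing so. Nachman's method recovers the potential
\[
q=\Delta\phi+|\nabla\phi|^2,\qquad \phi=\tfrac12\log\gamma,
\]
as a high frequency limit of scattering data. If $\nabla\phi\notin L^2$ there is no such potential, and the limit does not exist even after averaging (Corollary \ref{diverge}). We show that the divergence can be calculated from the data and removed. The main result is the following.

\begin{theorem}\label{main}
Let $n\ge3$, $2<p\le3$ and $2/p<s<1$, and suppose that
\begin{equation}\label{range}
(1-s)\Big(3p-2+\frac{4p}{sp-2}\Big)<p-2 .
\end{equation}
Then every conductivity $\gamma\in W^{s,p}(\Omega)$ can be reconstructed from $\Lambda_\gamma$ by the algorithm of Section \ref{outline}.
\end{theorem}

For each $p$, condition \eqref{range} holds when $s$ is close to $1$. For $p=3$ it reads $s>20/21$. By embedding, the theorem therefore covers $W^{s,p}$ with $p\ge3$, and $C^s(\overline\Omega)$, for $s>20/21$ in every dimension.

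The restriction $p>2$ is necessary. A bounded function in $W^{1,q}$ belongs to $W^{s,p}$ when $s<1$ and $sp<q$, so by \cite{C3} uniqueness itself fails when $s<1$ and $p\le2$. We do not claim that the range of $s$ is optimal. It falls short of the line $sp=2$, and for H\"older conductivities it is smaller than the uniqueness range of \cite{C2}.

The algorithm is also a regularization method. Let $B$ be the unit ball, and assume
\begin{equation}\label{normal}
\Omega=B,\qquad \operatorname{supp}\phi\subset\tfrac12B,\qquad \|\phi\|_{L^\infty}+\|\phi\|_{W^{s,p}}\le M .
\end{equation}

\begin{theorem}\label{noise}
Let $n,s,p$ be as in Theorem \ref{main}. There are $\mu,m_0>0$ depending on $s,p$, and $C,L_0$ depending also on $n,M$, with the following property. Suppose that $\gamma$ satisfies \eqref{normal}, $L\ge L_0$, and
\[
\|\Lambda-\Lambda_\gamma\|_{H^{1/2}\to H^{-1/2}}\le\exp(-L^{m_0}).
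\]
Then the function $g_L$ which the algorithm computes from $\Lambda$ satisfies
\[
\|g_L-\gamma^{1/2}\|_{L^2(B)}\le CL^{-\mu}.
\]
\end{theorem}

Thus noise of size $\varepsilon$ causes an error $O(|\log\varepsilon|^{-\mu/m_0})$. The operator $\Lambda$ need not be a Dirichlet to Neumann map.

Several ingredients are borrowed. The boundary integral equation is that of \cite{N88,Nov}, the mollified Liouville substitution comes from \cite{PPU}, and averaging over the complex frequency from \cite{HT}. The closest work is \cite{C1,C2}. From there we take the idea of treating together all exponentials with a given real part, discarding a subspace of dimension $o(T^{n-2})$ at frequency $T$, and estimating averaged trace norms. That a Born approximation captures the leading singularities is an old observation, see \cite{PS}. What we add is a second order expansion for a damped form of the measured scattering operator, $L^1$ estimates for its quadratic term, and the subtraction procedure.

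Section \ref{outline} describes the algorithm, and Sections \ref{bie}--\ref{last} prove Theorem \ref{noise}. The appendix reduces Theorem \ref{main} to it.

\section{Outline of the reconstruction}\label{outline}
As in \cite{N96,KT}, one begins by extending $\gamma$ to a ball. This is done in the appendix, and we assume \eqref{normal} from now on. Since \eqref{range} is an open condition, we may lower $s$ slightly and assume that $\|\phi\|_{H^s}\le C$ as well. Constants depend only on $n,s,p,M$. We write $\hat f(\xi)=\int e^{-ix\cdot\xi}f\,dx$ and
\[
\|f\|_*=\sup_{x\in\R^n}\|f\|_{L^1(x+B)}.
\]
The following exponents will be used:
\begin{gather*}
\kappa=sp+\frac4p-4,\qquad d=\frac{2p}{(p-2)(sp-2)},\\
\beta=2-2d(1-s),\qquad s_*=\frac{(p-2)\beta+sp}{2(p-1)} .
\end{gather*}
We have $\kappa+2-2s=2/d$ and $d>6$. Condition \eqref{range} is equivalent to
\begin{equation}\label{gain}
s+s_*>2,
\end{equation}
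and it implies $0<\kappa<1/3$, $s>6/7$ and $s_*<5/4$.

For $\eta\in\R^n\setminus\{0\}$ the operator $-(\nabla+\eta)^2$ has the symbol
\[
\ell_\eta(k)=|k|^2-|\eta|^2-2i\eta\cdot k,
\]
which vanishes on the sphere $\Sigma_\eta=\{k\perp\eta,\ |k|=|\eta|\}$. Let $G=\ell_\eta(D)^{-1}$ be Faddeev's Green operator. It maps $H^{-1}_{\rm comp}$ to $H^1_{\rm loc}$. With $dk$ the surface measure, put
\[
Eg(x)=\int_{\Sigma_\eta}e^{ik\cdot x}g(k)\,dk,\qquad g\in L^2(\Sigma_\eta),
\]
so that $E^*v=\hat v|_{\Sigma_\eta}$. Writing $\Sigma_\eta$ locally as a graph and using Plancherel's theorem in $n-2$ variables gives
\begin{equation}\label{trace}
\|Eg\|_{L^2(x+B)}\le C\|g\|_{L^2(\Sigma_\eta)}
\end{equation}
uniformly in $x$ and $\eta$.

Given the data $\Lambda$, let $\mathcal Nf=e^{-\eta\cdot x}(\Lambda-\Lambda_1)(e^{\eta\cdot x}f)$, viewed as a distribution supported on $\partial B$. Consider the equation
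\begin{equation}\label{BIE}
f+(G\mathcal Nf)|_{\partial B}=(Eg)|_{\partial B}\qquad\text{in }H^{1/2}(\partial B).
\end{equation}
Since $\Lambda_\gamma-\Lambda_1$ is smoothing, this is a Fredholm equation at the noise levels considered below. It need not be uniquely solvable. We let $f$ be its least squares solution of minimal norm, and define the \emph{scattering operator} on $L^2(\Sigma_\eta)$ by
\begin{equation}\label{S}
S_\eta g=E^*\mathcal Nf .
\end{equation}
This operator may have very large singular values. For $T\le|\eta|\le2T$ we damp them by passing to
\begin{equation}\label{damp}
\Theta(S_\eta)=S_\eta(I+R^{-2}S_\eta^*S_\eta)^{-1},\qquad R=T^{2-4/p}.
\end{equation}

Next we average. Fix a probability density $\nu\in C_c^\infty(1,\frac32)$ and a real radial $\chi\in C_c^\infty(8B)$ with $\chi=1$ on $4B$. Let $L\ge2$, $T\ge L^6$ and $P=\chi(D/L)$. For $\xi\ne0$, let $\langle\,\cdot\,\rangle_\xi$ be the average over orthonormal pairs $\omega,\omega'\in\xi^\perp$, distributed uniformly, and over $\sigma$ with density $T^{-1}\nu(\sigma/T)$. In this average $\tau=(\sigma^2+|\xi|^2/4)^{1/2}$. To a family of integral operators $X_\eta$ on $L^2(\Sigma_\eta)$ we assign the function $\cW[X]$ with
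\[
\widehat{\cW[X]}(\xi)=\chi(\xi/L)\,\big\langle X_{\tau\omega}(\sigma\omega'+\xi/2,\ \sigma\omega'-\xi/2)\big\rangle_\xi .
\]
The \emph{averaged scattering data} are
\begin{equation}\label{W}
W_{L,T}=\cW[\Theta(S)].
\end{equation}
We will see that $W_{L,T}$ is close to $P\Delta\phi+Q(\phi,\phi)$, where $Q=Q_{L,T}$ is the symmetric bilinear operator
\begin{gather}
\widehat{Q(f,g)}(\xi)=\frac{\chi(\xi/L)}{(2\pi)^n}\int m(\xi,k)\hat f(\xi-k)\hat g(k)\,dk,\label{Q}\\
m(\xi,k)=A-|k|^2|\xi-k|^2\Big\langle\frac{\sgn A\cdot\mathbf 1\{|A|>2\sigma\rho\}}{(A^2+\rho^2|\xi|^2)^{1/2}}\Big\rangle_\xi .\label{m}
\end{gather}
Here $A=k\cdot(k-\xi)$ and $\rho=((k\cdot\omega)^2+(k\cdot\omega')^2)^{1/2}$. Put
\[
\cC(f,g)=Q(f,g)-\nabla Pf\cdot\nabla Pg .
\]
Then $W_{L,T}-\cC(\phi,\phi)$ is close to the potential of the smooth conductivity $e^{2P\phi}$. The term $\cC(\phi,\phi)$ is large in general, but it hardly changes if $\phi$ is altered by a smoother function. So it is enough to know $\phi$ modulo such a function, and this can be read off from $W$.

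The algorithm at resolution $L$ is as follows. Set $T=L^{3/\kappa}$. Fix a real radial Littlewood--Paley partition $1=\sum\ch_K$ over $K=1,2,4,\dots$, where $\ch_K$ is supported in the annulus $\mathcal R_K=\{K/2\le|\xi|\le2K\}$ for $K\ge2$.
\begin{enumerate}
\item From \eqref{BIE}--\eqref{W} compute $W_{L,T}$, and $W_{K,K^d}$ for dyadic $2\le K\le T^2$.
\item Let $v_K=\re\Delta^{-1}\ch_K(D)W_{K,K^d}$ and $\lambda_K=K^{(\beta-sp)/(p-1)}$. With $[v]_\lambda$ the truncation of $v$ to $[-\lambda,\lambda]$, put
\[
\psi_K=\mathbf 1_{\mathcal R_K}(D)\big(\mathbf 1_B[v_K]_{\lambda_K}\big),\qquad \psi=\sum_{2\le K\le T^2}\psi_K .
\]
\item Put $q_L=\re\big(W_{L,T}-\cC(\psi,\psi)\big)$.
\item Minimize $\|(-\Delta+q_L)g\|_{L^1(B)}$, to within $1/L$, over $g\in C^\infty(\overline B)$ with $g|_{\partial B}=1$ and $0\le g\le\log L$. Call the result $g_L$.
\end{enumerate}
The first step solves linear equations, the next two are explicit, and the last is a linear program.

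\section{The boundary equation}\label{bie}
In this section we express $S_\eta$ through the interior. For a function $b$ and a vector field $J$, both bounded and supported in $B$, let
\[
\cV[b,J]w=-(\nabla+\eta)\cdot b(\nabla+\eta)w+\dv(Jw)-J\cdot\nabla w .
\]
Given a real $H\in C_c^\infty(B)$, put $a=e^{2(\phi-H)}$ and
\begin{equation}\label{V}
V=\cV[a-1,a\nabla H]+a|\nabla H|^2 .
\end{equation}
Then $u=e^{\eta\cdot x-H}w$ solves the conductivity equation if and only if $-(\nabla+\eta)^2w+Vw=0$.

\begin{lemma}\label{equiv}
Let $\Lambda=\Lambda_\gamma$. Restriction to $\partial B$ is a bijection from the solutions $w\in H^1_{\rm loc}(\R^n)$ of
\begin{equation}\label{LS}
w+GVw=Eg
\end{equation}
to the solutions $f$ of \eqref{BIE}, and $E^*Vw=E^*\mathcal Nf$. For general $\Lambda$ the same holds with $V$ replaced by $V+\mathcal E$, where
\[
\mathcal Ew=e^{-\eta\cdot x}(\Lambda-\Lambda_\gamma)(e^{\eta\cdot x}w|_{\partial B}).
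\]
\end{lemma}
\begin{proof}
Suppose that $e^{\eta\cdot x-H}w$ solves the conductivity equation in $B$, and let $f=w|_{\partial B}$. If $e^{-\eta\cdot x}z$ is harmonic near $\overline B$, the definitions of $\Lambda_\gamma$ and $\Lambda_1$ give $\langle Vw,z\rangle=\langle\mathcal Nf,z\rangle$. This applies to $z=e^{-ik\cdot x}$ with $k\in\Sigma_\eta$, and to the kernel of $G$ with pole outside $\overline B$. Hence $E^*Vw=E^*\mathcal Nf$, and $GVw=G\mathcal Nf$ outside $B$ and on $\partial B$. In particular the trace of a solution of \eqref{LS} solves \eqref{BIE}.

Conversely, let $f$ solve \eqref{BIE}, and define $w$ in $B$ by the Dirichlet problem with trace $f$. Then $e^{\eta\cdot x}(w+GVw-Eg)$ is harmonic in $B$ with zero trace, so it vanishes. Outside $B$, equation \eqref{LS} defines $w$. For general $\Lambda$ the same term is added to $Vw$ and to $\mathcal Nf$, and the argument is unchanged.
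\end{proof}

\section{From $\Lambda_\gamma$ to two Born terms}\label{born}
Fix $T\ge64$ and let $H$ be a mollification of $\phi$ at length $1/T$. Put
\[
h=\phi-H,\qquad F=T|h|+|\nabla H|,\qquad N=T^{n-2},\qquad\theta=T^{2-sp},
\]
and $r=p/(p-2)\ge3$. Then $F$ is supported in $B$, $F\le CT$ and $\|F\|_p\le CT^{1-s}$. It follows that
\begin{equation}\label{F}
\|F\|_2\le CT^{1-s},\qquad T^{2-t}\|F\|_t^t\le C_t\theta\quad(t\ge p).
\end{equation}
Write $V=V_1+V_2+V_3$, where
\[
V_1=\cV[2h,\nabla H],\qquad V_2=\cV[2h^2,2h\nabla H]+|\nabla H|^2
\]
are the linear and quadratic parts in $\phi$. The first two Born terms are
\[
S^{(1)}=E^*V_1E,\qquad S^{(2)}=E^*(V_2-V_1GV_1)E .
\]

Let $\E$ be the average over $\eta=\tau\omega$, with $\omega\in S^{n-1}$ and $\tau\in[T,2T]$ uniform. For a family of operators depending on $\eta$, with singular values $s_j$, put
\[
\tn X_t=\Big(N^{-1}\,\E\sum_js_j(X)^t\Big)^{1/t}.
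\]
These norms obey H\"older's inequality and complex interpolation, the endpoint $t=\infty$ being the supremum of the operator norm. All families below are measurable, since they are formed by algebraic operations and spectral calculus. We refer to \cite{Sim} for singular value inequalities. The aim of this section is the following estimate.

\begin{theorem}\label{expansion}
There is $\varepsilon_0>0$ such that, if $\|\Lambda-\Lambda_\gamma\|\le\varepsilon_0e^{-5T}$, then
\[
\tn{\Theta(S)-S^{(1)}-S^{(2)}}_1\le CT^{-\kappa}.
\]
\end{theorem}

We start with two facts about the spheres $\Sigma_\eta$; compare \cite{HT,C2}.

\begin{lemma}\label{geom}
(a) Let $\eta$ be distributed as above and let $k$ be uniform on $\Sigma_\eta$. For fixed $\xi\ne0$, the probability that $|\ell_\eta(k+\xi)|\le t$ is at most $Ct^2(T|\xi|)^{-2}$.

(b) Fix $\tau$, and write $k,k'\in\Sigma_{\tau\omega}$ as $\sigma\omega'\mp\xi/2$ with $|\omega'|=1$. Then $d\omega\,dk\,dk'$ is the product of $c_n\tau^2\sigma^{n-4}|\xi|^{-2}d\xi$ on $\{|\xi|<2\tau\}$ and the uniform probability on orthonormal pairs $\omega,\omega'\in\xi^\perp$.
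\end{lemma}
\begin{proof}
(a) For $k=\tau\omega'$ we have $\ell_\eta(k+\xi)=|\xi|^2+2\tau\xi\cdot\omega'-2i\tau\xi\cdot\omega$. The pair $\tau(\xi\cdot\omega',\xi\cdot\omega)/|\xi|$ is distributed like the first two coordinates of $\eta$, and so has density at most $CT^{-2}$.

(b) The measure is invariant under $O(n)$, so it suffices to find the distribution of $|\xi|$. The angle $\vartheta$ between $k$ and $k'$ has the distribution $c\,\tau^{2n-4}\sin^{n-3}\vartheta\,d\vartheta$. Now use $\sin\vartheta=\sigma|\xi|/\tau^2$ and $d|\xi|=\sigma\,d\vartheta$.
\end{proof}

Write $G=ZUZ$, where $Z=|\ell_\eta(D)|^{-1/2}$ and $U$ is a unitary Fourier multiplier. Since $1/\ell_\eta$ is locally integrable, $Z$ maps $L^2$ to $H^1(B)$, with norm polynomial in $T$. Let $\Pi$ be the Fourier projection to the complement of the cube $[-M_0T,M_0T]^n$, and $\Pi^\perp=I-\Pi$. The constant $M_0\ge8$ is chosen in the proof of Theorem \ref{expansion}. Finally put $\cD w=(w,T^{-1}\nabla w)$.

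\begin{lemma}\label{schatten}
Let $2\le t<4$, and let $\Phi$ be bounded and supported in $B$, with $T|b|+|J|\le\Phi$. Then $\cV=\cV[b,J]$ satisfies
\begin{align}
\tn{\Phi\cD E}_t+\tn{Z\cV E}_t&\le C\|\Phi\|_t,\label{sch1}\\
\tn{\Phi\cD Z\Pi^\perp}_t+\tn{Z\cV Z\Pi^\perp}_t&\le CT^{2/t-1}\|\Phi\|_t .\label{sch2}
\end{align}
\end{lemma}
\begin{proof}
The bound for $\Phi\cD E$ follows by interpolation between \eqref{trace} and the Hilbert--Schmidt case, where it is read off from the kernel. The bound for $\Phi\cD Z\Pi^\perp$ follows from the Kato--Seiler--Simon inequality $\|f(x)g(D)\|_{\mathfrak S_t}\le C\|f\|_t\|g\|_t$ \cite[Theorem 4.1]{Sim}, because the integral of $|\ell_\eta|^{-t/2}$ over the cube is at most $CT^{n-t}$. Since $\|\Pi Z\nabla\|+T\|\Pi Z\|\le C$,
\begin{equation}\label{high}
\|\Pi Z\cV w\|_2\le C\|\Phi\cD w\|_2 .
\end{equation}
This settles $\Pi Z\cV E$ and $\Pi Z\cV Z\Pi^\perp$.

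In the cube, $|\ell_\eta(k)|$ is comparable to $T\dist(k,\Sigma_\eta)$. For $\delta\in2^{\mathbb Z}$, $\delta\le CT$, let $\Pi_\delta$ be the projection to the part of the cube where $\delta/2<\dist(k,\Sigma_\eta)\le\delta$. The Fourier transform of $\cV e^{ik\cdot x}$ at $k'=k+\xi$ is
\begin{equation}\label{kernel}
\tfrac12\big(\ell_\eta(k)+\ell_\eta(k')-|\xi|^2\big)\hat b(\xi)+i\xi\cdot\hat J(\xi).
\end{equation}
If $k,k'$ lie in the shells $\delta\le\delta'$, its modulus is at most $C(\delta'+|\xi|)(T|\hat b|+|\hat J|)$. For fixed $\xi$, the volume of the set of such $k$ is at most $C\delta^2$ times the surface measure of
\[
\{k_0\in\Sigma_\eta:\ \dist(k_0+\xi,\Sigma_\eta)\le3\delta'\}.
\]
By Lemma \ref{geom}(a) the mean of this surface measure is at most $CN\min(1,\delta'/|\xi|)^2$. The case $\delta'\le\delta$ is symmetric. Plancherel's theorem now gives
\[
\tn{\Pi_{\delta'}Z\cV E}_2\le C\sqrt{\delta'/T}\,\|\Phi\|_2,\qquad
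\tn{\Pi_{\delta'}Z\cV Z\Pi_\delta}_2\le C\frac{\sqrt{\delta\delta'}}T\|\Phi\|_2 .
\]
The operator norms of these blocks are at most $C\sqrt{T/\delta'}\,\|\Phi\|_\infty$ and $C\|\Phi\|_\infty/\sqrt{\delta\delta'}$. The blocks are linear in $(Tb,J)$, so interpolation bounds their $t$-norms by
\[
C(\delta'/T)^{2/t-1/2}\|\Phi\|_t\qquad\text{and}\qquad C(\delta\delta'/T^2)^{2/t-1/2}T^{2/t-1}\|\Phi\|_t .
\]
These can be summed because $t<4$.
\end{proof}

Call a family $X$ \emph{thin} if $\E\sum_j\min(1,s_j(X))^p\le CN\theta$. This is the case if $\tn X_p^p\le C\theta$. Sums of thin families are thin by Ky Fan's inequality $s_{2j-1}(X+X')\le s_j(X)+s_j(X')$, and $XX^*$ is thin if $X$ is. Cutting the singular value decomposition of a thin family at a fixed level $c\le1$ gives
\begin{equation}\label{split}
X=X_0+X_1,\quad \|X_0\|\le c,\quad\tn{X_0}_r\le C\theta^{1/r},\quad\E\rank X_1\le Cc^{-p}N\theta .
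\end{equation}

\begin{proof}[Proof of Theorem \ref{expansion}]
We assume $\Lambda=\Lambda_\gamma$ until the last step. Note that
\begin{equation}\label{arith}
T^{2-2s}\theta^{1/r}=R\,\theta=R^{1-p/2}T^{p(1-s)}=T^{-\kappa},\qquad R^{-1}T^{2-2s}\le T^{-\kappa}.
\end{equation}
Put $\cB=ZVZ$, $\cA=U^*+\cB$, $Y=ZVE$ and $Y'=E^*VZ$. The solutions of \eqref{LS} are the functions $w=Eg-Zv$ with $v\in L^2$ and $\cA v=Yg$, and for them
\[
E^*Vw=E^*VEg-Y'v .
\]
Taking the adjoint of $V$ replaces $\eta$ by $-\eta$, which changes neither $Z$ nor $E$. So every statement on $Y$ has a counterpart for $Y'$, which we mark with a prime.

\emph{Step 1: removal of operators of small rank.} Let $v=\Pi v$ and $w=Zv$. Since $a$ is bounded above and below and $F\le CT$,
\[
\re(\cA v,v)\ge c\|\nabla w\|_2^2-CT\|\nabla w\|_2\|w\|_2-CT^2\|w\|_2^2 .
\]
Here $\|w\|_2\le\|\nabla w\|_2/(M_0T)$. We fix $M_0$ so large that the right side is at least $c'\|v\|_2^2$. Then $U^*+\Pi\cB\Pi$ has a uniformly bounded inverse.

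Let $F_0=a^{1/2}|\nabla H|$ and $\Xi=\Pi^\perp ZF_0$. By \eqref{F} and \eqref{sch2}, $\Xi$ is thin. Moreover $\|\Pi ZF_0\|\le C$, and
\[
\cB\Pi^\perp=Z\cV[a-1,a\nabla H]Z\Pi^\perp+(\Pi ZF_0)\Xi^*+\Xi\Xi^* .
\]
Hence $\cB\Pi^\perp$ is thin, and by taking adjoints so is $\cB-\Pi\cB\Pi$. Split the latter as $\cB_0+\cB_1$, and $\Xi$ as $\Xi_0+\Xi_1$, according to \eqref{split}. If the level $c$ is small, then
\[
\cA_0=\cA-\cB_1=U^*+\Pi\cB\Pi+\cB_0
\]
has a uniformly bounded inverse. Put
\[
Y_0=Y-\Xi_1F_0E=Z\cV[a-1,a\nabla H]E+(\Pi ZF_0+\Xi_0)F_0E
\]
and
\[
\widetilde S=E^*VE-Y_0'\cA_0^{-1}Y_0 .
\]
By \eqref{sch1},
\begin{equation}\label{Y}
\tn{Y_0}_2+\tn{Y_0}_p\le CT^{1-s}.
\end{equation}

The condition $\cB_1\cA_0^{-1}Yg=0$ defines a subspace of codimension at most $\rank\cB_1$. For $g$ in this subspace, $v=\cA_0^{-1}Yg$ solves $\cA v=Yg$. By Lemma \ref{equiv}, equation \eqref{BIE} is then solvable. Its least squares solution is therefore a solution, and corresponds to an element of $v+\ker\cA$. Since $\dim\ker\cA\le\rank\cB_1$, the operator $S$ differs from $E^*VE-Y'\cA_0^{-1}Y$ by rank at most $2\rank\cB_1$. Consequently
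\begin{equation}\label{rank}
\E\rank(S-\widetilde S)\le CN\theta .
\end{equation}

\emph{Step 2: the damping.} We have $\|\Theta(X)\|\le R$ and
\[
\rank(\Theta(X)-\Theta(X'))\le3\rank(X-X').
\]
So \eqref{rank} gives $\tn{\Theta(S)-\Theta(\widetilde S)}_1\le CR\,\theta$.

By \eqref{kernel}, $S^{(1)}$ has the kernel $\widehat{\Delta\phi}(k'-k)$. The mean of $\sigma^{n-4}$ in $\tau$ is at most $CT^{n-4}$, also for $n=3$. Thus Lemma \ref{geom}(b) yields
\[
\tn{S^{(1)}}_2^2\le C\int_{|\xi|\le4T}|\xi|^2|\hat\phi|^2\,d\xi\le CT^{2-2s}.
\]
The operator $E^*(V_2+V_3)E$ has the form $(F\cD E)^*X(F\cD E)$ with $\|X\|\le C$. By \eqref{sch1} and \eqref{Y}, $\tn{\widetilde S-S^{(1)}}_{p/2}\le CT^{2-2s}$.

The singular values of $\widetilde S-\Theta(\widetilde S)$ are the images of those of $\widetilde S$ under the increasing function $x^3/(R^2+x^2)$. This function is at most $R^{1-t}x^t$ for $1\le t\le3$. Use Ky Fan's inequality, with $t=2$ for $S^{(1)}$ and $t=p/2$ for the rest. By \eqref{arith} we obtain
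\[
\tn{\Theta(S)-\widetilde S}_1\le CT^{-\kappa}.
\]

\emph{Step 3: the higher Born terms.} With $Y_1=ZV_1E$,
\[
\widetilde S-S^{(1)}-S^{(2)}=E^*V_3E-(Y_0'UY_0-Y_1'UY_1)-Y_0'(\cA_0^{-1}-U)Y_0 .
\]
As a form in $\cD w$, the operator $V_3$ has coefficients bounded by $CF^3/T$. Hence $\tn{E^*V_3E}_1\le CT^{-1}\|F\|_3^3\le C\theta$.

For the second term write $Y_0-Y_1=D_1+D_2$, where
\[
D_1=Z\cV[a-1-2h,(a-1)\nabla H]E+\Pi ZF_0^2E,\qquad D_2=\Xi_0F_0E .
\]
By \eqref{sch1} and \eqref{F}, $\tn{D_1}_2\le C\|F^2/T\|_2\le C\theta^{1/2}$. Since $1/p'=1/r+1/p$, we also have $\tn{D_2}_{p'}\le C\theta^{1/r}T^{1-s}$. The operator $Y_1$ obeys \eqref{Y} as well. By H\"older's inequality the second term has $1$-norm at most $CT^{2-2s}\theta^{1/r}$.

For the third term use
\[
\cA_0^{-1}-U=-\cA_0^{-1}(\cB_0+\Pi\cB\Pi)U .
\]
H\"older's inequality with exponents $p,r,p$ bounds the contribution of $\cB_0$ by $CT^{2-2s}\theta^{1/r}$. Next, $\Pi\cB\Pi UY_0=\Pi ZV\Pi GVE$. For $k\in\Sigma_\eta$ let $w_k=\Pi GVe^{ik\cdot x}$. We can write $Ve^{ik\cdot x}=\dv f_1+Tf_2$ with $|f_1|+|f_2|\le CF$. Mikhlin's theorem, and the boundedness on $L^p$ of the projection to a cube, give $\|\cD w_k\|_p\le CT^{-1}\|F\|_p$. Estimate \eqref{high} holds also for $V$, with $\Phi=CF$. Therefore
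\begin{align*}
\|\Pi ZVw_k\|_2&\le C\|F/T\|_{2r}\|F\|_p\\
&\le CT^{-sp/(2r)}T^{1-s}\le C\theta^{1/r}T^{1-s},
\end{align*}
where we used $sp\le4$. Integrating the square over $k$ gives the same bound for $\tn{\Pi\cB\Pi UY_0}_2$. Together with \eqref{Y} and \eqref{arith}, this proves the theorem for exact data.

\emph{Step 4: noise.} Replace $V$ by $V+\mathcal E$ in $\cA,Y,Y'$ and $E^*VE$, keeping the finite rank operators of Step 1. The change is at most $C\varepsilon_0T^Ce^{-T}$, measured in the operator norm for $\cA_0$, in the Hilbert--Schmidt norm for $Y_0,Y_0'$, and in the trace norm for $E^*VE$. If $\varepsilon_0$ is small, $\cA_0$ still has a uniformly bounded inverse, and \eqref{rank} holds as before. The operator $\widetilde S$ changes by $O(T^{-1})$ in $\tn{\cdot}_1$ and in $\tn{\cdot}_{p/2}$, so the conclusions of Steps 2 and 3 persist.
\end{proof}

\section{The quadratic term}\label{quad}
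We now apply $\cW$ to Theorem \ref{expansion}. Throughout this section $L\ge2$ and $T\ge L^6$.

\begin{lemma}\label{back}
$\|\cW[X]\|_*\le CL^2\tn X_1$.
\end{lemma}
\begin{proof}
Let $\rho_\eta(x)=\iint X_\eta(k',k)e^{i(k'-k)\cdot x}dk\,dk'$ be the diagonal of the kernel of $EX_\eta E^*$. The singular value decomposition and \eqref{trace} give $\|\rho_\eta\|_*\le C\|X_\eta\|_{\mathfrak S_1}$. By Lemma \ref{geom}(b) and $\sigma\,d\sigma=\tau\,d\tau$,
\[
\cW[X]=\E\,w_\tau(D)\rho_{\tau\omega},\qquad w_\tau(\xi)=c\,\frac{|\xi|^2\chi(\xi/L)\,\nu(\sigma/T)}{\tau\sigma^{n-3}},
\]
where $\sigma=(\tau^2-|\xi|^2/4)^{1/2}$. The convolution kernel of $w_\tau(D)$ has $L^1$ norm at most $CL^2/N$.
\end{proof}

\begin{lemma}\label{formula}
For $f,g\in H^{3/2}(\R^n)$,
\begin{equation}\label{QW}
Q(f,g)=P(\nabla f\cdot\nabla g)-\cW[E^*(\Delta f)G(\Delta g)E],
\end{equation}
and the last term has $*$-norm at most $CL^2T^{-1}\|f\|_{\dot H^{3/2}}\|g\|_{\dot H^{3/2}}$.
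\end{lemma}
\begin{proof}
By Lemma \ref{geom}(a), the mean of $|\ell_\eta(k+\xi)|^{-1}$ over $\eta$ and $k\in\Sigma_\eta$ is at most $C/(T|\xi|)$. Hence $\tn{Z(\Delta g)E}_2\le CT^{-1/2}\|g\|_{\dot H^{3/2}}$. With Lemma \ref{back} this gives the bound, and it justifies the use of Fubini's theorem below.

Note that $A$ is the multiplier of $\nabla f\cdot\nabla g$, and that
\[
\ell_{\tau\omega}(\sigma\omega'-\xi/2+k)=A+2\sigma\omega'\cdot k-2i\tau\omega\cdot k .
\]
Average the reciprocal over the rotations of $(\omega,\omega')$ in their own plane. The result is
\[
\frac1{2\pi i}\oint_{|z|=1}\frac{dz}{-\rho(\tau-\sigma)z^2+Az+\rho(\tau+\sigma)} .
\]
The denominator is a concave quadratic with discriminant $A^2+\rho^2|\xi|^2$, and its values at $\pm1$ are $2\sigma\rho\pm A$. It has no root in the unit disc if $|A|<2\sigma\rho$. If $|A|>2\sigma\rho$ it has one, with residue $\sgn A\,(A^2+\rho^2|\xi|^2)^{-1/2}$. This gives \eqref{m}.
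\end{proof}

Applied to $S^{(2)}$, Lemma \ref{back} would lose the factor $L^2$, which is all that the operator $\Delta^{-1}$ in the algorithm gains. The next estimate avoids this loss. Put
\[
\|f\|_{(T)}=\|\min(|k|,T)\hat f\|_2 .
\]

\begin{proposition}\label{bilinear}
(a) $\|Q(f,g)\|_*\le C\log L\,\|f\|_{(T)}\|g\|_{(T)}$.

(b) If $2-s\le t\le3/2$, then $\|\cC(f,g)\|_*\le CL^{2-s-t}\log L\,\|f\|_{H^s}\|g\|_{H^t}$.
\end{proposition}
\begin{proof}
Suppose first that $\hat g$ is supported in $K\le|k|<2K$, where $K\ge32L$. Then only the frequencies of $f$ between $K/2$ and $4K$ contribute to $Q(f,g)$. We claim that
\begin{equation}\label{dyadic}
\|Q(f,g)\|_*\le C\log L\,\min(K,T)^2\|f\|_2\|g\|_2 .
\end{equation}
On the region in question, $\frac34|k|^2\le A\le\frac54|k|^2$. Let $\alpha$ be the sine of the angle between $\xi$ and $k$, and put
\[
x=\frac{A}{T\alpha|k|},\qquad y=\frac{|\xi\wedge k|^2}{A^2}\le\frac19 .
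\]
We have $\rho=\alpha|k|\upsilon$, where $\upsilon$ is the length of the projection of a unit vector in $\R^{n-1}$ to a random plane. The probability that $\upsilon\le x$ is at most $Cx^2$. Since $|k|^2|\xi-k|^2=A^2(1+y)$, formula \eqref{m} becomes
\begin{equation}\label{Psi}
m=A\big(1-\Psi(x,y)\big),\qquad\Psi(x,y)=(1+y)\,\E_\upsilon\frac{\Gamma(x/2\upsilon)}{(1+y\upsilon^2)^{1/2}},
\end{equation}
where $\Gamma(z)=\int_0^z\nu$. Thus
\[
|(x\partial_x)^i\partial_y^j\Psi|\le C_{ij}\min(1,x^2).
\]
For $x\ge3$, which holds when $\alpha\le K/(4T)$, the function $\Psi$ is independent of $x$ and equals $1$ at $y=0$. In particular $|m|\le C\min(K,T)^2$.

The contribution of $|\xi|\le2$ therefore satisfies \eqref{dyadic} in the supremum norm. Split the rest smoothly into $O(\log L)$ pieces on which $|\xi|\sim\lambda$. It suffices to bound each piece in $L^1(\R^n)$, and for this we use the following remark. If a multiplier has the form
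\begin{equation}\label{rep}
\int e^{-iz\cdot\xi}\,\widetilde m(z,k)\,dz,\qquad\int\sup_k|\widetilde m(z,k)|\,dz\le C_1,
\end{equation}
then the bilinear operator is an integral of translates of the products $f\cdot\widetilde m(z,D)g$. So it maps $L^2\times L^2$ to $L^1$ with norm at most $C_1$. Suppose that a multiplier is supported in a fixed box in $\xi$, and that its $\xi$-derivatives of order at most $n+1$ are bounded by $C_2$ after the box is rescaled to the unit cube. Then \eqref{rep} holds with $C_1=CC_2$.

If $K\ge4T$, then $m$ is $Ay$ times a smooth function of $y$, and the remark applies on a cube of side $C\lambda$ with $C_1=C\lambda^2$. If $K<4T$, it applies to the term $A$ with $C_1=CK^2$. It remains to treat $A\Psi$ for $K<4T$.

Let $\alpha_j=2^jK/(8T)$. Split $A\Psi$ smoothly into pieces supported in $\alpha\le2\alpha_0$ for $j=0$, and in $\alpha_j/2\le\alpha\le2\alpha_j$ for $j\ge1$. For each $j$ take a maximal $\alpha_j$-separated set of unit vectors $e$. Decompose $g=\sum_eg_e$ orthogonally, according to which $e$ is nearest to $k/|k|$. For $k$ in the spectrum of $g_e$, the $j$th piece is supported in the box
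\[
|\xi\cdot e|\le C\lambda,\qquad|\xi\wedge e|\le C\alpha_j\lambda .
\]
In the rescaled variables, $\xi\wedge k/(\alpha_j\lambda K)$ is linear with bounded coefficients. Hence $\alpha^2/\alpha_j^2$, $A/K^2$ and $y$ have bounded derivatives on the support. For $j\ge1$ the same is true of $\log x$, and $x\sim2^{-j}$. For $j=0$ there is no dependence on $x$. So \eqref{rep} holds with $C_1=C4^{-j}K^2$.

The frequencies $\xi-k$ which occur lie in a double cone of aperture $C\alpha_j$ about $e$. We may therefore replace $f$ by its projection $f_e$ to that cone. The cones have bounded overlap, so
\[
\sum_e\|f_e\|_2\|g_e\|_2\le C\|f\|_2\|g\|_2 .
\]
Summation in $j$ proves \eqref{dyadic}.

If $\hat g$ is supported in $|k|\ge32L$, then $Pg=0$, and both (a) and (b) follow by summing \eqref{dyadic} over $K$. If $\hat g$ is supported in $|k|<32L$, we may assume that $\hat f$ is supported in $|k|<40L$. Then (a) follows from Lemma \ref{formula}. For (b), the last term of \eqref{QW} is at most $CT^{-1}L^{5-s-t}\|f\|_{H^s}\|g\|_{H^t}$. What remains is a commutator, which we treat as in \cite{CET}. If $\varrho$ is the kernel of $P$ and $u_z=u(\cdot-z)$, then
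\[
P(uv)-Pu\,Pv=\frac12\iint\varrho(z)\varrho(z')(u_z-u_{z'})(v_z-v_{z'})\,dz\,dz' .
\]
Consequently
\begin{align*}
\|P(\nabla f\cdot\nabla g)-\nabla Pf\cdot\nabla Pg\|_1&\le CL^{-2}\|\nabla^2f\|_2\|\nabla^2g\|_2\\
&\le CL^{2-s-t}\|f\|_{H^s}\|g\|_{H^t}.\qedhere
\end{align*}
\end{proof}

\begin{theorem}\label{data}
If $\|\Lambda-\Lambda_\gamma\|\le\varepsilon_0e^{-5T}$, then
\[
\|W_{L,T}-P\Delta\phi-Q(\phi,\phi)\|_*\le CL^2T^{-\kappa}.
\]
\end{theorem}
\begin{proof}
Clearly $\cW[S^{(1)}]=P\Delta\phi$. By Theorem \ref{expansion} and Lemma \ref{back}, it suffices to show that $\cW[S^{(2)}]=Q(\phi,\phi)$. For fixed $L$ and $T$, both sides are continuous quadratic functions of $\phi$ in the $L^2$ norm, by \eqref{sch1} and Proposition \ref{bilinear}(a). So we may assume that $\phi$ is smooth.

Fix $\eta$ and consider the conductivity $e^{2t\phi}$ for small $t$. By Lemma \ref{equiv}, its scattering operator is $E^*V(I+GV)^{-1}E$, whether \eqref{V} is formed with $tH$ or with $t\phi$ in place of $H$. With the second choice, $V=t\Delta\phi+t^2|\nabla\phi|^2$. Comparing the coefficients of $t^2$ gives
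\[
S^{(2)}=E^*\big(|\nabla\phi|^2-(\Delta\phi)G(\Delta\phi)\big)E .
\]
Now apply \eqref{QW}.
\end{proof}

The following corollary is not needed for the algorithm. It shows that the subtraction cannot be omitted.

\begin{corollary}\label{diverge}
If $\Lambda=\Lambda_\gamma$ and $\gamma\notin W^{1,2}(B)$, then
\[
\limsup_{T\to\infty}\|W_{2,T}\|_*=\infty .
\]
\end{corollary}
\begin{proof}
Let $I(x)=\int_{|k|\le x}|k|^2|\hat\phi|^2dk$. Then $I(x)\to\infty$ and $I(x)/x\to0$. Integrate $\re\widehat{Q(\phi,\phi)}$ against a smooth radial probability density supported in $|\xi|\le\delta$, where $\delta\le1$. The frequencies $|k|<64$ contribute $O_\delta(1)$ by Proposition \ref{bilinear}(a). For the others, \eqref{Psi} gives
\[
m=|k|^2(1-\Psi(x,0))+O\big(\delta\min(|k|,T)^2\big).
\]
The first term is nonnegative. It is at least $|k|^2/2$ if $\alpha\ge1/2$ and $|k|\le cT$, for a small constant $c$. Replacing $\hat\phi(\xi-k)$ by $\hat\phi(-k)$ costs $C\delta(\|\phi\|_{(T)}^2+1)$, because $\phi$ has compact support. So the integral is at least
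\[
c'I(cT)-C\delta\|\phi\|_{(T)}^2-C_\delta .
\]
There are arbitrarily large $T$ such that $I(x)/x\le I(cT)/(cT)$ for all $x\ge cT$. For these, $\|\phi\|_{(T)}^2\le CI(cT)$. If $\delta$ is fixed small enough, the integral tends to infinity along such $T$. Theorem \ref{data} completes the proof.
\end{proof}

\section{From $W_{L,T}$ to $\gamma$}\label{last}
We now justify steps (2)--(4) of the algorithm. Let $T=L^{3/\kappa}$, and fix $m_0>6d/\kappa$. The largest frequency parameter in step (1) is at most $T^{2d}=L^{6d/\kappa}$. Under the hypotheses of Theorem \ref{noise}, with $L_0$ large, Theorem \ref{data} therefore applies to all the data used. Write $\phi_K=\ch_K(D)\phi$.

The first lemma says that step (2) finds $\phi$ up to an error with more than one derivative.

\begin{lemma}\label{sing}
For $2\le K\le T^2$ we have $\|\psi_K-\phi_K\|_2^2\le CK^{-2s_*}\log K$.
\end{lemma}
\begin{proof}
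Apply Theorem \ref{data} and Proposition \ref{bilinear}(a) with the parameters $K$ and $K^d$. Since $\|\phi\|_{(K^d)}\le CK^{d(1-s)}$ and $2-d\kappa=2d(1-s)$,
\[
\|v_K-\phi_K\|_{L^1(B)}\le CK^{-2}\big(K^{2d(1-s)}\log K+K^{2-d\kappa}\big)\le CK^{-\beta}\log K .
\]
With $\lambda=\lambda_K$ we have
\[
\|[v_K]_\lambda-[\phi_K]_\lambda\|_{L^2(B)}^2\le2\lambda\|v_K-\phi_K\|_{L^1(B)}\le C\lambda K^{-\beta}\log K
\]
and
\[
\|[\phi_K]_\lambda-\phi_K\|_2^2\le\lambda^{2-p}\|\phi_K\|_p^p\le C\lambda^{2-p}K^{-sp}.
\]
By the choice of $\lambda$, both $\lambda K^{-\beta}$ and $\lambda^{2-p}K^{-sp}$ equal $K^{-2s_*}$. The $L^2$ norm of $\phi_K$ outside $B$ decays faster than any power of $K$. Finally, $\mathbf 1_{\mathcal R_K}(D)$ is a contraction which fixes $\phi_K$.
\end{proof}

By \eqref{gain} we can fix $t$ with $2-s<t<s_*$, and then $\mu_1$ with $0<\mu_1<s+t-2$.

\begin{lemma}\label{pot}
$\|q_L-\Delta P\phi-|\nabla P\phi|^2\|_{L^1(B)}\le CL^{-\mu_1}$.
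\end{lemma}
\begin{proof}
By Theorem \ref{data} and the choice of $T$,
\[
\|W_{L,T}-\cC(\phi,\phi)-\Delta P\phi-|\nabla P\phi|^2\|_*\le CL^{-1}.
\]
Write $\phi-\psi=e_1+e_2$ with $e_2=\sum_{K>T^2}\phi_K$. Lemma \ref{sing} gives $\|e_1\|_{H^t}\le C$, and hence $\|\psi\|_{H^s}\le C$. Moreover $Pe_2=0$ and $\|e_2\|_{(T)}\le CT^{1-2s}$. By symmetry,
\[
\cC(\phi,\phi)-\cC(\psi,\psi)=\cC(\phi+\psi,e_1)+Q(\phi+\psi,e_2).
\]
Proposition \ref{bilinear} bounds the $*$-norm of the right side by $C(L^{2-s-t}+T^{2-3s})\log L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{noise}]
Take a real $\zeta\in C_c^\infty(B)$ equal to $1$ on $\frac34B$, and put
\[
g_0=e^{\zeta P\phi},\qquad q_0=\Delta g_0/g_0 .
\]
Then $C^{-1}\le g_0\le C$ and $\|g_0-\gamma^{1/2}\|_{L^2(B)}\le CL^{-s}$. Outside $\frac34B$, the function $P\phi$ and its derivatives decay rapidly in $L$. So Lemma \ref{pot} gives $\|q_L-q_0\|_{L^1(B)}\le CL^{-\mu_1}$.

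For large $L$ the function $g_0$ is admissible in step (4). Hence the infimum there is at most $CL^{-\mu_1}$, and since $0\le g_L\le\log L$,
\[
\|(-\Delta+q_0)g_L\|_{L^1(B)}\le CL^{-\mu_1}\log L .
\]
The quotient $v=g_L/g_0$ equals $1$ on $\partial B$, is bounded by $C\log L$, and satisfies
\[
-\nabla\cdot g_0^2\nabla v=g_0(-\Delta+q_0)g_L .
\]
Multiplying by $v-1$ and integrating gives $\|\nabla v\|_2^2\le CL^{-\mu_1}\log^2L$. By Poincar\'e's inequality,
\[
\|g_L-g_0\|_{L^2(B)}\le CL^{-\mu_1/2}\log L .
\]
The theorem follows with any $\mu<\mu_1/2$.
\end{proof}

\section*{Appendix}
We deduce Theorem \ref{main} from Theorem \ref{noise}. After a dilation we may assume that $\overline\Omega\subset\frac14B$.

We use the following boundary result of Brown \cite{Br}, in the form given by Ponce-Vanegas \cite[Theorem 1.1(A)]{PV}. Let $\gamma\in W^{s,p}(\Omega)$ be a conductivity on a bounded Lipschitz domain, with $1<p<\infty$ and $s>1/p$. Then for almost every $x\in\partial\Omega$ there are explicit voltages $f_j$, independent of $\gamma$, such that $\langle\Lambda_\gamma f_j,f_j\rangle$ converges to the trace of $\gamma$ at $x$.

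Thus the trace of $\phi$, a bounded element of $W^{s-1/p,p}(\partial\Omega)$, is computed from $\Lambda_\gamma$. Extend it to $B\setminus\overline\Omega$ by a right inverse of the trace map. Truncate the extension at the supremum norm of the trace, and multiply it by a smooth cutoff which is supported in $\frac12B$ and equal to $1$ near $\overline\Omega$. Since $1/p<s<1$ and the traces from the two sides agree, this known function and $\phi$ together form an element of $W^{s,p}(B)$. The corresponding conductivity $\gamma'$ satisfies \eqref{normal} for some $M$.

The map $\Lambda_{\gamma'}$ is now obtained as in the appendix of \cite{KT}. For real $f$, Dirichlet's principle gives
\[
\langle\Lambda_{\gamma'}f,f\rangle=\min_{v|_{\partial B}=f}\Big(\int_{B\setminus\overline\Omega}\gamma'|\nabla v|^2dx+\langle\Lambda_\gamma v|_{\partial\Omega},v|_{\partial\Omega}\rangle\Big),
\]
where $v$ ranges over real functions in $H^1(B\setminus\overline\Omega)$. The right side involves only known quantities, and polarization yields $\Lambda_{\gamma'}$. Theorem \ref{noise} with $\Lambda=\Lambda_{\gamma'}$ shows that $g_L\to\gamma^{1/2}$ in $L^2(\Omega)$ as $L\to\infty$. This proves Theorem \ref{main}.

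\end{document}
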